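\documentclass{amsart}
\usepackage{a4wide,amssymb}

\def\AA{\mathcal A}\def\CC{\mathcal C}\def\DD{\mathcal D}\def\HH{\mathcal H}
\def\JJ{\mathcal J}\def\KK{\mathcal K}\def\NN{\mathcal N}\def\OO{\mathcal O}
\def\SS{\mathcal S}\def\TT{\mathcal T}\def\UU{\mathcal U}\def\VV{\mathcal V}
\def\WW{\mathcal W}\def\ZZ{\mathcal Z}
\def\t{\tau}\def\tm{\tau^{-1}}\def\Db{D^b}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\ext}{ext}\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\coh}{coh}\DeclareMathOperator{\md}{mod}
\DeclareMathOperator{\thick}{thick}\DeclareMathOperator{\Serre}{Serre}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\title{Hereditary Categories with Serre Duality over an Arbitrary Base}
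\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $R$ be a commutative ring and $\AA$ a connected $R$-linear hereditary category with Serre duality whose Hom and Ext modules have finite length. We show that, up to derived equivalence, $\AA$ is a directed union of module categories of hereditary artin algebras, a big tube, or a noncommutative regular projective curve with finitely many, possibly infinite, weights. No chain condition or bound on the rank is needed, and $R$ may be an imperfect field or the ring of integers. The main tool is an estimate for the self-extensions of the kernel and cokernel of a map $X\to\t X$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $R$ be a commutative ring. An $R$-linear hereditary abelian category $\AA$ is \emph{Ext-finite} if the modules $\Hom(X,Y)$ and $\Ext^1(X,Y)$ have finite length. It has \emph{Serre duality} if there is an exact auto-equivalence $\t$ of $\Db\AA$ with natural isomorphisms
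$$\Hom(X,Y[1])\cong\Hom(Y,\t X)^*,$$
where $(-)^*$ is the Matlis dual.

There are three basic sources of such categories. The first is the category $\md\Lambda$ for a hereditary artin algebra $\Lambda$. The second is a \emph{tube}, that is, a uniserial length category whose Ext-quiver is an oriented cycle. The finite abelian $p$-groups form a tube which is not linear over any field. The third is the category $\coh\OO$ for a sheaf $\OO$ of hereditary orders on a regular projective curve.

Each source has infinite versions. We will call a directed union of wide subcategories which are tubes a \emph{big tube}, and we allow this union to be a tube itself. Our main theorem (Theorem \ref{theorem:Main} in the text) says that directed unions within one of the three families account for everything.

\begin{theorem}\label{theorem:Introduction}
Let $\AA$ be a connected Ext-finite hereditary category with Serre duality over a commutative ring $R$. Then one of the following holds.
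\begin{enumerate}
\item $\Db\AA$ is a directed union of admissible subcategories of the form $\Db\md\Lambda$, where $\Lambda$ is a hereditary artin algebra.
\item $\AA$ is derived equivalent to a big tube.
\item $\AA$ is derived equivalent to a directed union of wide subcategories $\coh\OO_\alpha$. Here the $\OO_\alpha$ are hereditary orders on one regular projective curve over a residue field of $R$, in central simple algebras of one Brauer class, and the number of points where $\OO_\alpha$ is not maximal is bounded.
\end{enumerate}
\end{theorem}

The problem of classifying hereditary categories with Serre duality goes back to Reiten and Van den Bergh \cite{RV}, who solved it for noetherian categories over an algebraically closed field. Over such a field, Happel \cite{Ha} treated categories with a tilting object. Berg and van Roosmalen showed in \cite{BR1} that the noetherian categories generated by preprojectives come from strongly locally finite quivers, and removed the noetherian hypothesis in \cite{BR2} by means of thread quivers \cite{BR3}. Van Roosmalen introduced big tubes \cite{R2} and classified the numerically finite categories \cite{R3}.

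Less is known over other fields. Happel and Reiten \cite{HRe} classified the categories with a tilting object. Lenzing and Reiten \cite{LR} and Kussin \cite{Ku} studied noetherian categories without projectives. We use \cite{HRe} and \cite{Ku} to recognize the pieces of our directed unions. Theorem \ref{theorem:Introduction} cannot be reduced to the algebraically closed case, because an inseparable field extension may destroy heredity, and because there may be no base field at all.

When the rank is finite, the unions stabilize. The following result (Corollary \ref{corollary:Finite} in the text) extends the main theorem of \cite{R3} to every base.

\begin{theorem}
Let $\AA$ be as in Theorem \ref{theorem:Introduction}. If the exceptional sequences in $\AA$ have bounded length, then $\AA$ is derived equivalent to $\md\Lambda$ for a hereditary artin algebra $\Lambda$, to a tube, or to $\coh\OO$ for a hereditary order $\OO$ on a regular projective curve.
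\end{theorem}

For $R=\mathbb Z$ these theorems cover all connected hereditary categories with Serre duality whose Hom and Ext groups are finite, which is the setting of Hall algebras.

We do not settle one natural question. We expect each category in case (1) to be derived equivalent to one with enough projectives, as is shown in \cite{BR2} for categories generated by preprojectives over an algebraically closed field. This is not proved here.

The proof starts from an idea in \cite{R3}, namely to study a nonzero map $X\to\t X$ where $X$ has few self-extensions. We bound the self-extensions of its kernel and cokernel by counting lengths only (Lemma \ref{lemma:Inequality}). The argument therefore works over any base, and also modulo a Serre subcategory. Applied to the Serre subcategory generated by the rigid objects, it shows that either every object lies in a subcategory generated by an exceptional sequence, or there is a tube. As in \cite{R1,R3}, we then tilt until a spherical object becomes simple, and use it to define a rank. The objects of rank zero are controlled by a numerical characterization of big tubes (Proposition \ref{proposition:BigTube}).

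\section{Preliminaries}

\subsection{Conventions}
All categories are essentially small and $R$-linear. Let $\AA$ be a connected Ext-finite hereditary category with Serre duality and let $\DD=\Db\AA$. All Hom modules are supported at one maximal ideal $\mathfrak m$, and we put $k=R/\mathfrak m$. We write $\Ext$ for $\Ext^1$, and $\hom$ and $\ext$ for lengths over $R$. We put
$$h(X)=\hom(X,X),\qquad e(X)=\ext(X,X),\qquad \chi(X,Y)=\hom(X,Y)-\ext(X,Y).$$
Since $\Ext$ is right exact in both variables,
\begin{equation}\label{eq:Image}
\ext(Z,Y)\geq e(I)\quad\text{if $I$ is the image of a map $Y\to Z$.}
\end{equation}

An object $X$ is a \emph{brick} if $\End X$ is a division ring. It is \emph{rigid} if $e(X)=0$, and \emph{exceptional} if it is rigid and indecomposable. It is \emph{spherical} if it is a brick with $\t X\cong X$, and \emph{null} if $\chi(X,-)=0$ or, equivalently, $\chi(-,X)=0$. We call an object \emph{uniserial} if its subobjects form a chain, possibly infinite. It is \emph{local} if it has a greatest proper subobject.

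A \emph{wide} subcategory is a full subcategory closed under kernels, cokernels and extensions. A \emph{block} is a connected direct factor. Every thick subcategory $\TT$ of $\DD$ is the derived category of the wide subcategory $\TT\cap\AA$, see \cite{Br}. We write $\thick(-)$ and $\Serre(-)$ for the thick and the Serre subcategory generated by a class of objects.

We will use Gabriel's criterion \cite{Ga}: a length category is a tube if its Ext-quiver is an oriented cycle and each nonzero $\Ext$ between simple objects is one-dimensional on both sides.

\subsection{Hearts}
Let $\leq$ be the preorder on the indecomposable objects of $\DD$ generated by $X\leq X[1]$, and by $X\leq Y$ whenever $\Hom(X,Y)\neq0$. The almost split triangles show that $\t X\leq X$. We call $X$ \emph{directing} if $X\not\leq\t X$.

Let $\VV$ be a class of indecomposable objects which is closed under successors. Assume that every indecomposable object has a shift in $\VV$ and a shift outside $\VV$. Then the additive closure $\HH$ of $\VV\setminus\VV[1]$ is a hereditary abelian category with $\Db\HH\cong\DD$, see \cite{RV,CR}. We call $\HH$ a \emph{heart}, and we say it is \emph{stable} if $\t\HH=\HH$. In that case $\t$ is an exact auto-equivalence of $\HH$. The opposite category, the blocks and the $\t$-stable wide subcategories of $\HH$ are again stable.

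\begin{lemma}\label{lemma:Stable}
If some indecomposable object $X$ is not directing, then $\DD$ has a stable heart.
\end{lemma}

\begin{proof}
Let $\VV$ consist of the successors of $X$. If $\Hom(Y,Z)\neq0$, then $Z\leq\t Y[1]\leq Y[1]$. By connectedness, every indecomposable $Y$ thus satisfies $Y[-n]\leq X\leq Y[n]$ for some $n$. Since $X\not\leq X[-1]$, the class $\VV$ defines a heart. It is stable because $X\leq\t X$.
\end{proof}

\subsection{Exceptional subcategories}
Exceptional objects are bricks, and the indecomposable summands of a rigid object may be ordered to form an exceptional sequence \cite[\S4]{HRi}. In the other direction, suppose that $\Ext(X_i,X_j)=0$ for $i\leq j$. Successive universal extensions then give a rigid generator of $\thick(X_1,\dots,X_n)$.

Hence a thick subcategory is generated by an exceptional sequence if and only if it is generated by a rigid object. Such a subcategory $\TT$ will be called \emph{exceptional}. It is admissible, and so are its perpendicular categories $\TT^\perp$ and ${}^\perp\TT$. An admissible subcategory has Serre duality, and its translation is $\t$ followed by the right adjoint of the embedding \cite{BK}.

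Let $E$ be rigid and let $U\subseteq X$ be the \emph{trace} of $E$, that is, the image of a universal map $E^n\to X$. Then $\Ext(E,U)=0$, and so $\Hom(E,X/U)=0$. Dually, the kernel $U'$ of a universal map $X\to E^n$ satisfies $\Hom(U',E)=0$. We will combine this with the following analogue of a lemma of Mukai \cite{Mu}.

\begin{lemma}\label{lemma:Mukai}
Let $0\to U\to X\to V\to0$ be exact with $\Hom(U,V)=0$. Then $e(U)\leq e(X)$ and $e(V)\leq e(X)$. If $e(V)=e(X)$, then $\Ext(X,U)\to\Ext(X,X)$ is zero.
\end{lemma}

\begin{proof}
The map $\Ext(V,V)\to\Ext(X,V)$ is injective and $\Ext(X,X)\to\Ext(X,V)$ is surjective. If $e(V)=e(X)$, then both are bijective. The claim about $U$ is dual.
\end{proof}

Let $\HH$ be stable, $\TT$ exceptional and $X\in\HH$. We will write
$$X_\TT\to X\to X'\to X_\TT[1]$$
for the functorial triangle with $X_\TT\in\TT$ and $X'\in\TT^\perp$.

\begin{lemma}\label{lemma:Projection}
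The cohomology of $X_\TT$ lies in degrees $0$ and $1$, and $J=H^1X_\TT$ is injective in $\TT\cap\HH$. There is an exact sequence
$$\Hom(X,X_\TT[1])\to\Ext(X,X)\to\Hom(X',X'[1])\to\Hom(J,\t X)^*.$$
If $\Hom(X',X'[1])=0$, then $\thick(\TT,X)$ is exceptional.
\end{lemma}

\begin{proof}
For $Y\in\TT\cap\HH$ we have $\Hom(Y,X_\TT[i])=\Hom(Y,X[i])$, which is zero for $i\neq0,1$. This gives the first two claims. For the sequence, apply $\Hom(X,-)$ and use $\Hom(X,X_\TT[2])=\Ext(X,J)$.

Finally, write $X'=A[1]\oplus B$ with $A,B\in\HH$. We have $\Ext(A,B)=\Hom(X,X'[2])=0$. If $\Hom(X',X'[1])=0$, then $A$ and $B$ are rigid and $\Hom(A,B)=0$. So $\TT$, $A$ and $B$ are generated by one exceptional sequence.
\end{proof}

\section{Rigid and Spherical Objects}

In this section, $\HH$ is a stable category. For an indecomposable object $X$, let $d(X)$ be the length of $\End X/\rad\End X$, and put
$$\mu(X)=e(X)-d(X).$$
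Since $\Ext(X,X)$ is a module over the local ring $\End X$, the number $\mu(X)$ is a multiple of $d(X)$.

\subsection{The basic estimate}

\begin{lemma}\label{lemma:Inequality}
Let $\varphi:X\to\t X$ be a nonzero map with kernel $K$ and cokernel $C$. Then $e(K)+e(C)<2e(X)$. If $X$ is indecomposable, then $e(K)+e(C)\leq2\mu(X)$.
\end{lemma}

\begin{proof}
Serre duality gives
\begin{align*}
e(K)&=\hom(K,\t K)\leq\hom(K,\t X)=\hom(X,K)-\chi(X,K),\\
e(C)&=\hom(C,\t C)\leq\hom(X,C)=\hom(C,\t X)+\chi(X,C).
\end{align*}
Moreover $\chi(X,C)-\chi(X,K)=\chi(X,\t X)-\chi(X,X)=2e(X)-2h(X)$. It remains to note that $\Hom(X,K)$ and $\Hom(C,\t X)$ are proper one-sided ideals of $\End X\cong\End\t X$.
\end{proof}

\subsection{Locally exceptional subcategories}
We will say a Serre subcategory $\SS$ is \emph{locally exceptional} if each of its objects lies in an exceptional subcategory $\TT$ with $\TT\cap\HH\subseteq\SS$. These $\TT$ form a directed set, and ``for large $\TT$'' will refer to this set. By Zorn's lemma, $\SS$ is contained in a maximal locally exceptional Serre subcategory.

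\begin{lemma}\label{lemma:Subobjects}
If $E$ is rigid, then $\Serre(E)$ is locally exceptional.
\end{lemma}

\begin{proof}
An object of $\Serre(E)$ is filtered by subquotients of $E$. So it lies in $\thick(E,G)$ for some $G\subseteq E^n$. Take $\TT=\thick(E)$. Then
$$\Hom(G',G'[1])=\Hom(G,G'[1])=\Hom(E^n/G,G'[2]).$$
This is zero because $G'$ has no cohomology in positive degrees. Now apply Lemma \ref{lemma:Projection}.
\end{proof}

\begin{lemma}\label{lemma:Shrink}
For rigid objects $E$ and $F$, there is a rigid object $G$ such that $E$ and $F$ lie in $\Serre(\tm G,G,\t G)$.
\end{lemma}

\begin{proof}
Let $U$ be the kernel of a universal map $F\to(\t E)^n$, and let $V$ be the quotient of $U$ by the trace of $\tm E$. By Lemma \ref{lemma:Mukai}, both $U$ and $V$ are rigid. From $\Hom(U,\t E)=0$ we get $\Ext(E,U)=0$, and hence $\Ext(E,V)=0$. From $\Hom(\tm E,V)=0$ we get $\Ext(V,E)=0$. Take $G=E\oplus V$.
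\end{proof}

The next result describes the only way in which a maximal subcategory can fail to be closed under $\t$.

\begin{proposition}\label{proposition:Loop}
Let $\SS$ be a maximal locally exceptional Serre subcategory with $\t\SS\not\subseteq\SS$. Then there are an exceptional object $J$ and an epimorphism $Y\to J$ such that $Y$ is a spherical object of $J^\perp$, and $\hom(Y,J)=\ext(Y,J)=h(Y)$.
\end{proposition}

\begin{proof}
There is an exceptional $P\in\SS$ with $\t P\notin\SS$. Consider any such $P$. If $P\in\TT$, then $(\t P)_\TT$ is the translate of $P$ in $\TT$, so it is a shift of an exceptional object. Let $J=H^1((\t P)_\TT)$.

Suppose that $\Hom(J,\t^2P)=0$ for arbitrarily large $\TT$. For these $\TT$, the category $\thick(\TT,\t P)$ is exceptional by Lemma \ref{lemma:Projection}. Lemma \ref{lemma:Subobjects} then shows that $\Serre(\SS,\t P)$ is locally exceptional, contrary to maximality.

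So for large $\TT$ we have $(\t P)_\TT=J[-1]$ and $\Hom(J,\t^2P)\neq0$. It follows that $\Hom(Z,\t P)=0$ and $\Hom(Z,J)\cong\Hom(P,Z)^*$ for $Z\in\TT\cap\HH$. In particular $\Hom(\SS,\t P)=0$, and $P$ is projective in $\SS$. Dually, an exceptional object of $\SS$ whose inverse translate is not in $\SS$ is injective in $\SS$. This applies to $J$, because $\Hom(\tm J,\t P)\neq0$.

We may assume $P$ is simple. Indeed, let $W$ be the image of a nonzero map $J\to\t^2P$, and let $W'\subseteq W$ be indecomposable. Then $\t^{-2}W'\subseteq P$ is projective in $\SS$, so $W'$ is rigid. Also $\tm W'\subseteq\t P$ is not in $\SS$. Hence $W'$ is injective in $\SS$. Thus all subobjects of $W$ split off, and we may replace $P$ by $\t^{-2}W'$ for a simple $W'$.

Put $X=\t P$, a simple object outside $\SS$, and fix a large $\TT$. The injective brick $J$ contains $P$ as an essential subobject, and there is an epimorphism $\pi:J\to\t X$. Since $X\subseteq\t J$, we have $\t J\notin\SS$. So $J$ is also projective in $\SS$, and is therefore local with top $\t X$. There are no nonzero maps between $X$ and $J$, and
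$$h(X)=h(J)=\ext(J,X)=\ext(X,J).$$
Let $0\to X\to Y\to J\to0$ be nonsplit. Then $Y\in J^\perp$ and $\End Y\cong\End X$, and $\hom(Y,J)=\ext(Y,J)=h(Y)$.

Let $K$ be the kernel of $Y\to J\to\t X$. We claim that $K\cong\t J$. Let $\eta\in\Ext(J,K)$ be the pushout of the class of $Y$ along $X\to K$. It is nonzero because $\Hom(J,K/X)=0$. It is also the pullback along $\pi$ of the sequence $0\to K\to Y\to\t X\to0$. Choose $g:K\to\t J$ which pairs nontrivially with $\eta$. The two descriptions of $\eta$ show that $g|_X\neq0$ and $\t\pi\circ g\neq0$.

The restriction $\Ext(J,X)\to\Ext(P,X)$ is bijective, being a surjection between modules of equal length. Hence $X$ is essential in $K$, and $g$ is a monomorphism. It is an epimorphism because $\t J$ is local. This proves the claim.

The map $Y\to\t X\to\t Y$ thus has kernel and cokernel $\t J$. The right adjoint $\rho$ of $J^\perp\to\DD$ kills $\t J$, so that $\rho\t Y\cong Y$.
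\end{proof}

\subsection{Existence of spherical objects}
Let $\KK$ be the Serre subcategory generated by all rigid objects. It is $\t$-stable.

\begin{proposition}\label{proposition:Spherical}
If $\KK$ is locally exceptional and $\KK\neq\HH$, then $\HH$ has a spherical object.
\end{proposition}

\begin{proof}
Let $\mu_0\geq0$ be the least value of $\mu$ on the indecomposable objects outside $\KK$. We call the objects attaining it \emph{minimal}. Every $Z\notin\KK$ has $e(Z)>\mu_0$. So by Lemma \ref{lemma:Inequality}, if $X$ is minimal, then the kernel or the cokernel of each nonzero $\varphi:X\to\t X$ lies in $\KK$. We say an object is \emph{$\KK$-free} if it has no nonzero subobject in $\KK$.

\smallskip
\emph{Step 1. Let $X$ be minimal, let $Z\notin\KK$, and assume there is a homomorphism of $R$-algebras $\End X\to\End Z$. Then $e(Z)\geq e(X)$. If equality holds, then $Z$ has a minimal summand.}

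Let $Z_1\notin\KK$ be an indecomposable summand of multiplicity $n$. Then $\End X$ acts on a module of length $nd(Z_1)$, so $nd(Z_1)\geq d(X)$. Hence $e(Z)\geq n^2e(Z_1)\geq\mu(Z_1)+d(X)\geq e(X)$.

\smallskip
\emph{Step 2. Let $X$ be minimal and let $\varphi:X\to\t X$ be nonzero with kernel $K\in\KK$. Then:
\begin{itemize}
\item[(a)] $e(H^0X')=e(X)$ for large $\TT$;
\item[(b)] for every $\psi:X\to\t X$ and $W\in\KK$, all composites $W\to X\to\t X$ and $X\to\t X\to W$ through $\psi$ are zero;
\item[(c)] the image of $\varphi$ is $\KK$-free and has a minimal summand.
\end{itemize}}

Take $\TT$ containing $K$ and $\t K$, and let $J=H^1X_\TT$, a rigid object. Let $U\subseteq X$ be the trace of $\tm J$. By Step 1 and Lemma \ref{lemma:Mukai}, the map $\Ext(X,U)\to\Ext(X,X)$ is zero. By Serre duality, $\varphi$ vanishes on $U$.

So every map $J\to\t X$ has its image in $\t K$. This image is injective in $\TT\cap\HH$, and is therefore a summand of $\t K$. But a nonzero summand $J_0$ of $\t K$ is not injective there, because $\tm J_0\in\TT$. Hence $\Hom(J,\t X)=0$.

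Lemma \ref{lemma:Projection} now gives $e(H^0X')\leq\hom(X',X'[1])\leq e(X)$. The object $H^0X'$ is isomorphic to $X$ in $\HH/\KK$, and $\End X$ acts on it. By Step 1 we have equality, which is (a). Moreover, $\Hom(X,X_\TT[1])\to\Ext(X,X)$ is zero.

Thus for $W\in\KK$, all maps $\Ext(X,W)\to\Ext(X,X)$ induced by $W\to X$ are zero. So are all maps $\Ext(W,X)\to\Ext(X,X)$ induced by $X\to W$. By Serre duality, this is (b).

By (b), the kernel $K$ is the largest subobject of $X$ in $\KK$. So $X/K$ is $\KK$-free and $\End X$ acts on it. Now (c) follows from Lemma \ref{lemma:Mukai} and Step 1.

\smallskip
\emph{Step 3. Let $X$ be minimal and $\KK$-free, and let $\varphi:X\to\t X$ be a monomorphism. Then its cokernel $C$ lies in $\KK$.}

Suppose $C\notin\KK$. Then $0<e(C)\leq2\mu_0$. Put $t=h(X)-d(X)$. Every quotient $V$ of $C$ satisfies
$$e(V)\leq\hom(X,V),\qquad \ext(X,V)=\hom(V,\t X)\leq t.$$
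Since $\chi(X,C)=2e(X)-2h(X)$, we find $\hom(X,C)\leq2\mu_0-t$. If $V$ is the image of an endomorphism of $C$, then
$$e(V)+e(C/V)\leq\hom(X,V)+\hom(X,C/V)\leq\hom(X,C)+\ext(X,V)\leq2\mu_0,$$
so $V$ or $C/V$ lies in $\KK$.

We apply this to idempotent and to nilpotent endomorphisms. We find that $C$ has exactly one indecomposable summand $C_1\notin\KK$, and that the ideal $\mathfrak a\subseteq\End C$ of maps with image in $\KK$ has colength $d(C_1)$. Let $U=\bigcap_{g\in\mathfrak a}\ker g$. Then $C/U\in\KK$. By Step 2(b), the composite $\bar\psi:X\to\t X\to C$ has its image in $U$, for every $\psi:X\to\t X$.

Suppose first that the image of some $\bar\psi$ is not in $\KK$. Then $\hom(X,\t U)=\ext(U,X)>\mu_0$ by \eqref{eq:Image}. Consider the exact sequence
$$0\to\Hom(C,\t C)\to\Hom(\t X,\t C)\to\Hom(X,\t C)\to\Ext(C,\t C).$$
The last map sends $\Hom(X,\t U)$ into the image of $\Ext(C,\t U)\to\Ext(C,\t C)$. This map is dual to the restriction $\End C\to\Hom(U,C)$, which kills $\mathfrak a$. So its image has length at most $d(C_1)$. Therefore
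$$e(C)\leq\hom(X,C)-\hom(X,\t U)+d(C_1)<\mu_0+d(C_1).$$
This gives $\mu(C_1)<\mu_0$, a contradiction.

Hence all $\bar\psi$ have their image in $\KK$. There is then a subobject $\tilde X$ with $\varphi X\subseteq\tilde X\subseteq\t X$ and $\tilde X/\varphi X\in\KK$ which contains the image of every $\psi$. The cokernel of $\psi$ is not in $\KK$. So every nonzero $\psi$ has its kernel in $\KK$, and is a monomorphism.

Take a large $\TT$ containing $\tilde X/\varphi X$, and let $Z=H^0X'=H^0\tilde X'$. Every nonzero $\psi$ induces an endomorphism of $Z$ which is a monomorphism in $\HH/\KK$. Since $\mu_0$ is a positive multiple of $d(X)$, Step 2(a) gives $e(Z)=e(X)\leq2\mu_0$. So $Z$ has exactly one indecomposable summand $Z_1\notin\KK$. The resulting linear map $\Hom(X,\t X)\to\End Z_1/\rad\End Z_1$ is injective. Thus $d(Z_1)\geq e(X)\geq e(Z_1)$, and $\mu(Z_1)\leq0<\mu_0$. This is again a contradiction.

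\smallskip
\emph{Step 4.} After passing to the opposite category if necessary, there is a pair $(X,\varphi)$ as in Step 2. So there is a minimal $\KK$-free object $X_1$. By Step 3, every nonzero map $X_1\to\t X_1$ has its cokernel in $\KK$. By the dual of Step 2(c), its image has a minimal summand $S$ with no nonzero quotient in $\KK$. As a subobject of $\t X_1$, the object $S$ is also $\KK$-free.

Every nonzero map $S\to\t S$ is therefore a monomorphism or an epimorphism. By Step 3 and its dual, it is an isomorphism. Such maps exist because $e(S)>0$. Hence $S$ is spherical.
\end{proof}

\section{Null Bricks and Big Tubes}

Let $\HH$ be stable and let $Y$ be null. Then
\begin{equation}\label{eq:Null}
\hom(Y,Z)=\ext(Y,Z)=\hom(Z,\t Y).
\end{equation}
This number does not increase when $Z$ is replaced by a subobject or by a quotient. We will refer to this property as \emph{monotonicity}.

\begin{proposition}\label{proposition:BigTube}
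Let $Y$ be a null brick. Then $\SS=\Serre(Y)$ is a block of $\HH$, and it is a big tube. More precisely, the following hold.
\begin{enumerate}
\item The factors $Y_1,\dots,Y_n$ of any finite chain $0=U_0\subset\dots\subset U_n=Y$ are the simple objects of a wide subcategory which is a tube, and $\SS$ is the directed union of these tubes.
\item Every indecomposable object of $\SS$ is uniserial, with simple top and simple socle.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\Delta=\End Y$ and $d=h(Y)=e(Y)$.

\smallskip
\emph{The object $Y$ is uniserial.} The space $\Hom(Y,\t Y)$ is one-dimensional over $\End\t Y$, so all its nonzero elements have the same kernel. By \eqref{eq:Null}, every nonzero quotient of $Y$ has a nonzero map to $\t Y$. So this kernel contains all proper subobjects. Thus every null brick is local.

Let $U$ be a proper nonzero $\Delta$-stable subobject, and let $V=Y/U$. We have $\Hom(Y,U)=0=\Hom(V,Y)$, hence $\Ext(Y,U)=0=\Ext(V,Y)$. So $U$ and $V$ are rigid, and
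$$d\leq h(U)=h(V)=-\chi(U,V)\leq\ext(U,V)\leq d.$$
Thus $U$ and $V$ are Hom-orthogonal bricks with $\ext(U,V)=d$. A nonsplit extension $0\to V\to Y'\to U\to0$ is again a null brick, which we call a \emph{rotation} of $Y$. Since $Y'$ is local, so is $U$.

For an arbitrary nonzero subobject $U$, the finite sum $\sum_{\delta\in\Delta}\delta U$ is $\Delta$-stable, hence local, hence equal to one of its terms. So all nonzero subobjects are $\Delta$-stable and local, and they form a chain. Dually, all nonzero quotients of $Y$ have a simple socle.

\smallskip
\emph{The tubes.} Each $Y_i$ is a quotient of $Y$ or of a rotation. Call this object $Y'$. So $Y_i$ is a brick with $h(Y_i)=d$. For $j\neq i$, the object $Y_j$ is a subquotient of $\rad Y'$. Monotonicity gives $\Hom(Y',Y_j)=0$, and hence $\Hom(Y_i,Y_j)=0$.

Since $Y$ and its rotations are uniserial, $\Ext(Y_{j+1},Y_j)\neq0$, where the indices are read modulo $n$. From $\chi(Y,Y_j)=0$ we get $\sum_i\ext(Y_i,Y_j)=d$. By Gabriel's criterion, the objects filtered by the $Y_i$ form a tube.

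A subobject of an object of this tube is filtered by subobjects of the $Y_i$. So it lies in the tube of a finer chain. This proves (1) and (2).

\smallskip
\emph{The category $\SS$ is $\t$-stable.} Let $Y'$ and $Y''$ be null bricks with the same top. Monotonicity gives a nonzero map $Y'\to Y''$, and also a nonzero map from $Y''$ to its image. So the first map is an epimorphism. By symmetry, $Y'\cong Y''$.

Let $s$ be the top of $Y$. If $Y=s$, then $\t Y\cong Y$. Otherwise the top $s'$ of $\rad Y$ satisfies $\Ext(s,s')\neq0$, so that $s'\cong\t s$. Then $\t Y$ has the same top as a rotation. In both cases $\t Y\in\SS$. Dually, $\tm Y\in\SS$.

\smallskip
\emph{The category $\SS$ is a block.} Fix a simple object of $\SS$, and let $w(A)$ be its multiplicity in $A\in\SS$. For uniserial $A$ and $B$, a computation in a tube shows that $\hom(A,B)\to\infty$ as $\min(w(A),w(B))\to\infty$. Let $Y^{(n)}$ be the uniserial $n$-fold self-extension of $Y$.

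We claim that, for any $Z\in\HH$, the function $w$ is bounded on the uniserial subobjects and quotients of $Z$ in $\SS$. Suppose it is unbounded on the quotients. Then $\hom(Z,Y^{(n)})=\hom(\tm Y^{(n)},Z)$ is unbounded, so $w$ is also unbounded on the subobjects. The maps from such quotients to such subobjects give $h(Z)=\infty$, which is absurd. The other case is dual.

Let $A\subseteq A^+$ be uniserial objects of $\SS$ with $w(A^+/A)$ large. By the claim, every map $\tm A^+\to Z$ kills $\tm A$. So $\Ext(Z,A)\to\Ext(Z,A^+)$ is zero. We apply this to the quotients of $Z$ and find that any map from a subobject of $Z$ to $A$ extends to a map $Z\to A^+$, for a suitable $A^+$. Dually, any map from $A$ to a quotient of $Z$ lifts to $Z$, after $A$ is replaced by a uniserial object mapping onto it.

Now let $Z$ be indecomposable with $\Hom(Z,\SS)\neq0$. Then $Z$ has a uniserial quotient in $\SS$, say with socle $s$. All such quotients with socle $s$ are images of maps from $Z$ to one uniserial object. So there is one, say $A$, in which all the others embed.

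By lifting, we find a uniserial $A'\subseteq Z$ in $\SS$ which maps onto $A$, say with kernel $N$. By extending, we find a uniserial quotient $A''$ of $Z$ in $\SS$ into which $A'$ embeds. Then $A''/N$ is a quotient of $Z$ which contains $A'/N\cong A$. The choice of $A$ forces $A''=A'$. So $A'$ is a summand of $Z$, and $Z\in\SS$. The case $\Hom(\SS,Z)\neq0$ is dual.
\end{proof}

\section{Spherical Objects and Curves}

In this section, $\HH$ is connected and stable, and $S\in\HH$ is a spherical object which is not null. Put $d=h(S)$. The objects filtered by $S$ form a tube $\UU$, which is closed under almost split sequences. We define the \emph{rank} of an object by
$$r(X)=\chi(X,S)=-\chi(S,X)=\hom(X,S)-\hom(S,X).$$

\subsection{Making $S$ simple}
The next lemma replaces the twist functor of $S$ used in \cite{R1,R3}. Let $X\in\HH$ be indecomposable with $X\not\cong S$. Put $a=\hom(S,X)/d$ and $b=\hom(X,S)/d$. Bases of $\Hom(S,X)$ and $\Ext(S,X)$ over $\End S$ give a triangle
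$$S^a\oplus S^b[-1]\xrightarrow{\ u\ }X\to X^+\to S^a[1]\oplus S^b.$$

\begin{lemma}\label{lemma:Twist}
The object $X^+$ is indecomposable.
\end{lemma}

\begin{proof}
Every nonzero map $S[-1]\to S$ belongs to an almost split triangle, so it is killed by every map $S\to X$. Hence $u$ does not vanish on a nonzero summand.

The map $X\to X^+$ induces zero on $\Hom(S[i],-)$ for all $i$. By Serre duality it also induces zero on $\Hom(-,S[i])$. So the third map of the triangle is a left approximation of $X^+$ by sums of shifts of $S$. It is minimal because $u$ is radical.

A decomposition of $X^+$ therefore decomposes the triangle. One of the two summands has middle term zero in place of $X$, and then $u$ vanishes on a nonzero summand.
\end{proof}

\begin{lemma}\label{lemma:OneSide}
If $X\notin\UU$ is indecomposable, then $\Hom(X,-)$ is exact on $\UU$, and $a=0$ or $b=0$.
\end{lemma}

\begin{proof}
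The functor $\Hom(X,-)$ is exact on the almost split sequences of $\UU$. So $\hom(X,F)=\ell(F)\hom(X,S)$, where $\ell$ is the length in $\UU$. This gives exactness. A map $X\to S$ then lifts to arbitrarily long uniserial objects of $\UU$. Hence every composite $F\to X\to S$ with $F\in\UU$ is zero.

Suppose $a,b>0$. Then $H^0X^+\neq0$, so $X^+\in\HH$ by Lemma \ref{lemma:Twist}. The object $X^+$ is not in $\UU$, has the same rank as $X$, and maps onto $S^b$. So it again has nonzero maps from and to $S$.

Iterating gives maps $X=X_0\to X_1\to\cdots$ with kernels and cokernels in $\UU$. Let $F_n\in\UU$ be the kernel of $X\to X_n$. We have $\hom(X/F_n,S)=\hom(X,S)$ and $r(X/F_n)=r(X)$, so $\Hom(S,X/F_n)\neq0$. All maps $S\to X_n$ vanish in $X_{n+1}$, so $F_{n+1}\neq F_n$. Then $h(X)\geq\hom(X,F_n)$ is unbounded, a contradiction.
\end{proof}

Let $\HH_+$ and $\HH_-$ be the classes of indecomposable objects of positive and of negative rank.

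\begin{proposition}\label{proposition:Simple}
After changing the stable heart, and possibly passing to the opposite category, we may assume that $\HH_-$ is empty and $S$ is simple.
\end{proposition}

\begin{proof}
A proper nonzero quotient $V$ of $S$ has $r(V)<0$. So $S$ is simple if $\HH_-$ is empty.

Suppose $S$ has such a quotient $V$, and let $X\in\HH_-$. By Lemma \ref{lemma:Twist}, the map $S^a\to X$ is a monomorphism or an epimorphism. In the first case $X^+\in\HH_-$, and we may repeat. The $n$th object $X_n$ so obtained has $\chi(V,X_n)=\chi(V,X)-na\,r(V)$. When this is positive, there is a nonzero map $S\to V\to X_n$ which is not a monomorphism. So the process stops, and some $X_n$ is a quotient of $S^a$.

Consequently, $\Hom(X,Z)\neq0$ implies $\Hom(S,Z)\neq0$. Since also $\Hom(X,\UU)=0$, the class $\HH_-$ is closed under successors in $\HH$. Replacing $\HH_-$ by $\HH_-[-1]$ gives the required heart.

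Now suppose $S$ is simple. It suffices to show that $\HH_+$ or $\HH_-$ is empty. Let $Y\in\HH_+$ and $X\in\HH_-$. Put $Y(0)=Y$, and let $Y(-n-1)$ be the kernel of the universal map $Y(-n)\to S^{r(Y)/d}$. Then $Y/Y(-n)\in\UU$, and for all $N$ we have
\begin{equation}\label{eq:Growth}
\chi(Y(-n),N)=\chi(Y,N)+n\,r(Y)r(N)/d.
\end{equation}
If $N\in\UU$, then $\hom(Y(-n),N)$ is bounded in $n$. If $N\notin\UU$ is indecomposable, then
$$\hom(Y(-n),N)\leq\hom(Y,N)+\ext(Y/Y(-n),N)=\hom(Y,N)+n\,r(Y)\hom(N,S)/d.$$
Let $M$ be any object containing $Y$, and let $M_+$ be the sum of its summands in $\HH_+$. Comparing the growth of $\hom(Y(-n),Y)$ and $\hom(Y(-n),M)$ gives $r(Y)\leq r(M_+)$.

On the other hand, $S\subseteq X$ and $\Ext(S,Y)\neq0$. So there is an extension $0\to Y\to M\to X\to0$ whose restriction to $S$ does not split. Then $\hom(S,M)<\hom(S,X)$, and
$$r(M_+)\leq r(M)+\hom(S,M)=r(Y)-\hom(S,X)+\hom(S,M)<r(Y).$$
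This is a contradiction.
\end{proof}

From now on, $\HH$ is as in Proposition \ref{proposition:Simple}. The objects of rank zero form a Serre subcategory $\HH_0$. By Lemma \ref{lemma:OneSide} we have $\HH_0=\UU\times\ZZ$, where $\ZZ=S^\perp\cap\HH$ is stable. We keep the notation $Y(-n)$. For $Z\in\ZZ$ we have $\RHom(Y(-n),Z)=\RHom(Y,Z)$, and dually.

\begin{lemma}\label{lemma:Maps}
For $Y,N\in\HH_+$ and large $n$, some map $Y(-n)\to N$ has an image of positive rank.
\end{lemma}

\begin{proof}
A map whose image has rank zero has its image in $\ZZ$, so it extends to $Y$. Now use \eqref{eq:Growth}.
\end{proof}

\subsection{Objects of rank zero}
Among the objects of least positive rank, choose $L$ with $e(L)$ minimal, and then with $h(L)$ minimal. Then $L\in\HH_+$.

\begin{lemma}\label{lemma:Line}
No nonzero map $L\to\t L$ or $L\to L$ has an image of rank zero.
\end{lemma}

\begin{proof}
The kernel and the cokernel of such a map $L\to\t L$ would both have the rank of $L$, contradicting Lemma \ref{lemma:Inequality}.

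Let $I\neq0$ be the image of an endomorphism, and suppose $r(I)=0$. By the first part, $\Hom(I,\t I)=0=\Hom(I,\t L)$. So $I$ is rigid, and its trace $U\subseteq L$ satisfies $\Ext(L,U)=0$. Then $e(L/U)\leq e(L)$ by Lemma \ref{lemma:Mukai}. Moreover, $h(L/U)=\hom(L,L/U)=h(L)-\hom(L,U)<h(L)$. This contradicts the choice of $L$.
\end{proof}

\begin{proposition}\label{proposition:Torsion}
We have $\ZZ=\CC\times\JJ$, where $\Hom(L,\JJ)=0$ and $\Ext(L,\CC)=0$. Every block of $\CC$ is a big tube as in Proposition \ref{proposition:BigTube} and receives a nonzero map from $L$.
\end{proposition}

\begin{proof}
Let $f:L(-n)\to L$ be nonzero. If its image had rank zero, then $f$ would extend to $L$, contrary to Lemma \ref{lemma:Line}. So its kernel $K_f$ lies in $\ZZ$, and its cokernel is the sum of an object of $\UU$ and an object $C_f\in\ZZ$. We may regard $f$ as an endomorphism of $L$ in $\HH/\UU$ with kernel $K_f$ and cokernel $C_f$.

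The class $[C_f]-[K_f]$ is a multiple of $[S]$. So $C_f$ and $K_f$ have the same Euler pairings with the objects of $\ZZ$. For any two such maps $f$ and $g$, Lemma \ref{lemma:Line} gives $\Hom(C_f,K_g)=0=\Ext(K_g,C_f)$. Hence
$$\hom(K_g,C_f)=\chi(K_g,C_f)=\chi(C_g,K_f)\leq0,$$
and $\Hom(K_g,C_f)=0$. The kernel--cokernel sequence of a composite now shows that $C_{f^m}$ is an iterated extension of $m$ copies of $C_f$, and likewise for $K_{f^m}$. For $Z\in\ZZ$ we obtain
$$-\ext(L,Z)\leq m\chi(K_f,Z)=m\chi(C_f,Z)\leq\hom(L,Z)\qquad\text{for all }m.$$
Thus $C_f$ and $K_f$ are null in $\ZZ$.

By \eqref{eq:Growth}, the length of $\Hom(L(-n),L)$ is unbounded. So for $Z\in\ZZ$, any given map $L\to Z$ is killed by some $f\neq0$, and then it factors through $C_f$. In the same way, any given map $Z\to\t L$ factors through some $\t K_g$.

Let $\CC$ be the Serre subcategory generated by all $C_f$. Since $\Hom(C_f,\t K_g)=0$, monotonicity gives $\Hom(\CC,\t K_g)=0$. Hence $\Hom(\CC,\t L)=0$, that is, $\Ext(L,\CC)=0$.

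The functor $\Hom(L,-)$ is therefore exact and faithful on the wide subcategory $\WW=\CC\cap\thick(L,S)$. So $\WW$ is a length category, and it contains every $C_f$. Write $C_f=\bigoplus C_\Gamma$, where $\Gamma$ runs through the components of the Ext-quiver on the composition factors of $C_f$ in $\WW$. The corresponding summand of $C_{f^m}$ gives $m\chi(C_\Gamma,Z)\leq\hom(L,Z)$ for all $m$. So $\chi(C_\Gamma,Z)\leq0$. These numbers add up to zero, and hence each $C_\Gamma$ is null in $\ZZ$.

Let $W_i$ be the vertices of $\Gamma$, and let $c_i>0$ be their multiplicities in $C_\Gamma$. Then
$$c_i\,h(W_i)=\sum_jc_j\ext(W_j,W_i)=\sum_jc_j\ext(W_i,W_j).$$
Each $\ext$ in these sums is a multiple of $h(W_i)$. So a vertex with minimal $c_i$ has exactly one predecessor and one successor, and both have the same multiplicity. Thus $\Gamma$ is an oriented cycle and all $c_i$ are equal.

Successive nonsplit extensions give a brick $Y_\Gamma\in\WW$ in which each $W_i$ occurs once. It is null in $\ZZ$. By Proposition \ref{proposition:BigTube}, the category $\Serre(Y_\Gamma)$ is a block of $\ZZ$ and a big tube. These blocks make up $\CC$, and we let $\JJ$ be the sum of the other blocks. Every map from $L$ to $\JJ$ factors through some $C_f$, so it is zero.
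\end{proof}

\begin{proposition}\label{proposition:Free}
After a further change of the stable heart, we may assume that $\Hom(\HH_0,\HH_+)=0$. Then $\JJ=0$.
\end{proposition}

\begin{proof}
We first show that every object $X$ has subobjects $X_1$ and $X_2$ with
$$\Hom(X_1,\JJ)=0,\quad X/X_1\in\JJ,\qquad X_2\in\CC,\quad\Hom(\CC,X/X_2)=0.$$
It suffices to achieve this with $X/X_1$ and $X_2$ of rank zero, since $\JJ$ and $\CC$ are direct factors of $\HH_0$. We use induction on $r(X)$, the case $r(X)=0$ being clear.

For $X_1$, take a map $L(-n)\to X$ whose image has positive rank (Lemma \ref{lemma:Maps}). The image has no nonzero maps to $\JJ$, and we apply the induction hypothesis to the cokernel. For $X_2$, take a subobject $X''$ with $X/X''\in\UU$ and a map $X''\to\t L$ whose image has positive rank. Neither this image nor $X/X''$ receives a nonzero map from $\CC$, and we apply the induction hypothesis to the kernel.

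By Serre duality, both inclusions $X_i\subseteq X$ split. So $\Hom(\HH_+,\JJ)=0=\Hom(\CC,\HH_+)$. Thus $\JJ$ is closed under predecessors in $\HH$, and replacing $\JJ$ by $\JJ[1]$ gives the required heart.

We now choose $L$ and $\JJ$ anew in this heart. The same argument shows that $\JJ$ is a direct factor of $\HH$. Since $\HH$ is connected, $\JJ=0$.
\end{proof}

\subsection{The curve}
Let $\HH$ be as in Proposition \ref{proposition:Free}. We call the objects of $\HH_0$ \emph{torsion}, and the sums of objects of $\HH_+$ \emph{bundles}. A bundle of rank $r(L)$ is a \emph{line bundle}. Nonzero maps from a line bundle to a bundle are monomorphisms. In particular, line bundles are bricks.

For a bundle $X$, the functor $\Hom(X,-)$ is exact on $\HH_0$. Each block of $\HH_0$ is a big tube, and each of its simple objects is a subquotient of one brick $Y$. As $\hom(X,Y)$ is finite, $X$ has only finitely many simple quotients in the block. We call a block \emph{homogeneous} if $Y$ is simple. The simple objects of the other blocks are exceptional.

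For every line bundle $L'$ we have
\begin{equation}\label{eq:Vanishing}
\Ext(L(-n),L')=0\quad\text{for large }n.
\end{equation}
Indeed, a nonzero map $L'\to\t L$ has a torsion cokernel. This cokernel cannot map onto $\t L/\t L(-n)$ for all $n$. So the decreasing chain $\Hom(L',\t L(-n))$ reaches zero.

\begin{lemma}\label{lemma:Points}
The category $\HH_0$ has infinitely many blocks, and all but finitely many are homogeneous.
\end{lemma}

\begin{proof}
Suppose there are finitely many blocks. Then $L$ has a largest semisimple quotient $L/L'=S^b\oplus V$, where $V\in\ZZ$ and $b=r(L)/d$. Each $L(-n)$ maps onto $S^b$ and onto $V$, hence onto $L/L'$. For large $n$, this map lifts to $f:L(-n)\to L$ by \eqref{eq:Vanishing}. The cokernel of $f$ is torsion and has no simple quotient, so $f$ is an isomorphism. This contradicts \eqref{eq:Growth}.

By Lemma \ref{lemma:Maps}, the bundles $L$ and $\t L$ have a common subobject with torsion quotients. So outside finitely many blocks we have $\chi(Z,L)=\chi(Z,\t L)=-\chi(L,Z)$. Suppose $m$ of the remaining blocks are not homogeneous, and choose a simple quotient $s_i$ of $L$ in each of them. The kernel $L'$ of $L\to\bigoplus s_i$ satisfies
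$$\chi(L',L')=\chi(L,L)+\sum_ih(s_i)\geq\chi(L,L)+m.$$
But $L'$ is a brick, so $\chi(L',L')\leq h(L')\leq\hom(L',S)=r(L)$. Hence $m$ is bounded.
\end{proof}

We will use the following theorem of Kussin \cite[Theorem 7.11]{Ku}. Let $\HH'$ be a connected noetherian Ext-finite stable hereditary category with Serre duality over a field. Assume that it has an object of infinite length, and that its objects of finite length form infinitely many blocks. Then $\HH'\cong\coh\OO$ for a sheaf $\OO$ of hereditary orders in a central simple algebra over the function field of a regular projective curve.

\begin{theorem}\label{theorem:Curve}
Let $\DD$ have a spherical object $S$ which is not null. Then $\DD$ has a heart as in Theorem \ref{theorem:Introduction}(3). Moreover, there are infinitely many spherical objects $S_i\in S^\perp$ such that each $N\in S^\perp$ satisfies $\RHom(S_i,N)=0$ for all but finitely many $i$.
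\end{theorem}

\begin{proof}
Both statements are invariant under passing to the opposite category. For the first one, note that $\RHom(-,\OO_X)$, taken as a sheaf on the curve $X$, identifies $\coh\OO^{\rm op}$ with the category obtained from $(\coh\OO)^{\rm op}$ by shifting the torsion objects. So let $\HH$ be as above. The second statement follows from Lemma \ref{lemma:Points}, on taking the simple objects of the homogeneous blocks of $\ZZ$.

The category $\HH$ is $k$-linear. Indeed, $\mathfrak m$ kills the line bundles. By Lemma \ref{lemma:Maps}, \eqref{eq:Vanishing} and induction on the rank, every bundle contains a direct sum of line bundles with torsion quotient. So $\mathfrak m$ kills all bundles. Finally, each indecomposable torsion object is a subquotient of $L$, because $\Hom(L,-)$ is exact on $\HH_0$.

In each of the finitely many non-homogeneous blocks, choose a finite chain as in Proposition \ref{proposition:BigTube}(1). Call this choice $\alpha$. Let $Y_i$ run through all factors of these chains, and let $s_i$ be the top of $Y_i$. Let $\NN$ consist of the objects of these blocks which have no $s_i$ as a subquotient. Put
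$$\HH_\alpha={}^\perp\NN\cap\HH,\qquad E=\bigoplus_i\rad Y_i\in\NN.$$
The socle of each $\t Y_i$ is some $s_j$. So $E$ is rigid and $Y_i\in\HH_\alpha$.

We claim that $\HH_\alpha$ is a direct factor of ${}^\perp E\cap\HH$. Let $X\in{}^\perp E\cap\HH$ be indecomposable. Suppose $X$ is a bundle. Every simple object of $\NN$ is the top of a subobject of $E$. So $X$ has no simple quotient in $\NN$, and $X\in\HH_\alpha$.

Suppose $X\notin\NN$ lies in a non-homogeneous block. Its largest quotient in $\NN$ embeds in $E$, so its top is some $s_i$. Similarly, $\Hom(\tm E,X)=0$ shows that its socle is the socle of some $Y_j$. Thus $X$ is filtered by the $Y_i$.

Suppose finally that $X\in\NN$ has a nonzero map to $\HH_\alpha$. Then the socle of the image is the socle of some $Y_j$, so the image embeds in $\rad Y_j$. This is impossible, and the claim follows.

So $\HH_\alpha$ has Serre duality. Its torsion objects form one tube in each block of $\HH_0$. It is noetherian, because an ascending chain of subobjects eventually has constant rank, and torsion objects have finite length in $\HH_\alpha$. It is connected. It has no nonzero projective or injective objects: for bundles, use \eqref{eq:Growth} and $\Ext(S,X)\neq0$. Kussin's theorem now gives $\HH_\alpha\cong\coh\OO_\alpha$.

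Every object of $\HH$ lies in $\HH_\alpha$ once the chains are fine enough. If $L\in\HH_\alpha$, then every line bundle $L'\subseteq L$ contains one in $\HH_\alpha$, namely the kernel of a universal map $L'\to E^n$. So $L$ has the same endomorphism ring modulo torsion in $\HH_\alpha$ as in $\HH$. This division ring determines the curve and the Brauer class. The order $\OO_\alpha$ is maximal at the points belonging to homogeneous blocks.
\end{proof}

\section{Application to the Classification of Hereditary Categories}

\subsection{Unions of exceptional subcategories}
Let $\TT$ be a connected exceptional subcategory. Its rigid generator is a tilting object which is killed by $\mathfrak m$, so $\TT$ is $k$-linear. By the theorem of Happel and Reiten \cite{HRe}, together with \cite{LP}, there are two possibilities. Either $\TT\cong\Db\md\Lambda$ for a hereditary algebra $\Lambda$, or $\TT\cong\Db\coh\mathbb X$ for an exceptional curve $\mathbb X$. The latter is a category as in Kussin's theorem. All but finitely many of its tubes have a spherical simple object.

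\begin{proposition}\label{proposition:Union}
Assume that every object of $\DD$ lies in an exceptional subcategory, and that $\DD$ has no spherical object. Then every connected exceptional subcategory $\TT$ is of the form $\Db\md\Lambda$ with $\Lambda$ hereditary.
\end{proposition}

\begin{proof}
Suppose first that some heart of $\TT$ is a length category. It has finitely many simple objects and a nondegenerate Euler form. If it had no nonzero projective object, then it would be stable, and the sum of a $\t$-orbit of simple objects would be null. So some simple object has a projective cover. By Serre duality, a simple object has a projective cover if and only if it has an injective hull. By heredity, these properties pass to its neighbors in the Ext-quiver. Hence the heart is $\md\Lambda$.

Suppose now that no heart of $\TT$ is a length category. Choose a connected exceptional subcategory $\TT'$ containing $\TT$ and $\t\TT$. Then $\TT'\cong\Db\coh\mathbb X$.

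We claim that $\TT'\cap\TT^\perp$ contains no nonzero bundle $N$. A torsion sheaf in ${}^\perp N$ has no composition factor which receives a nonzero map from $\tm N$. So these sheaves lie in finitely many tubes and have bounded Loewy length. The torsion quotients in ${}^\perp N$ of a fixed sheaf thus have bounded length. Then $\TT\cap\coh\mathbb X$ would be artinian as well as noetherian. This proves the claim.

The category $\TT'\cap\TT^\perp$ is generated by one object, which is now torsion. A spherical simple sheaf $S$ outside its support lies in $\TT$. Then $\t S\in\TT'$, so $\t S$ is the translate of $S$ in $\TT'$. Thus $S$ is spherical in $\DD$, a contradiction.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{theorem:Main}
Every connected Ext-finite hereditary category with Serre duality over a commutative ring satisfies (1), (2) or (3) of Theorem \ref{theorem:Introduction}.
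\end{theorem}

\begin{proof}
A spherical object is not directing. So if $\DD$ has one, then there is a stable heart, and we obtain (2) from Proposition \ref{proposition:BigTube} or (3) from Theorem \ref{theorem:Curve}. We may thus assume that there is no spherical object.

If every object lies in an exceptional subcategory, then $\DD$ is the directed union of the connected ones, and Proposition \ref{proposition:Union} gives (1). This covers the case where all indecomposable objects are directing. Indeed, any finite set of them in $\AA$ may then be ordered so that $\Ext(X_i,X_j)=0$ for $i\leq j$. By Lemma \ref{lemma:Stable}, we may therefore assume that there is a stable heart $\HH$.

Suppose that every maximal locally exceptional Serre subcategory is $\t$-stable. By Lemma \ref{lemma:Shrink}, each object of $\KK$ lies in the $\t$-stable Serre subcategory generated by one rigid object. By Lemma \ref{lemma:Subobjects}, this is contained in a locally exceptional one. So $\KK$ is locally exceptional. Proposition \ref{proposition:Spherical} gives $\KK=\HH$, and we have (1).

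Otherwise, after passing to the opposite category if necessary, there are $J$ and $Y$ as in Proposition \ref{proposition:Loop}. If $Y$ is null, then Proposition \ref{proposition:BigTube} gives (2). We finish the proof by showing that $Y$ must be null.

Suppose it is not. The category $\DD$ is generated by $J^\perp$ and $\t J$, and $\chi(Y,\t J)=0$. So $Y$ is not null in $J^\perp$ either. Theorem \ref{theorem:Curve}, applied to the block of $Y$ in $J^\perp$, gives infinitely many spherical objects $S_i$ of $J^\perp$.

Let $\rho$ be the right adjoint of $J^\perp\to\DD$. The epimorphism $Y\to J$ lifts to $u:Y\to\rho J$, and it induces a surjection $\Ext(Y,Y)\to\Ext(Y,J)\neq0$. So $u$ does not kill the almost split class of $Y$ in $J^\perp$, and is therefore a split monomorphism. Write $\rho J=Y\oplus N$. From $\hom(Y,J)=\ext(Y,J)=h(Y)$ we get $\RHom(Y,N)=0$.

Hence $\RHom(S_i,J)=\RHom(S_i,\rho J)=0$ for some $i$. This means that $\t S_i\in J^\perp$. So $\t S_i=\rho\t S_i\cong S_i$, and $S_i$ is spherical in $\DD$. This contradicts our assumption.
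\end{proof}

\subsection{Categories of finite rank}
The classes of the members of an exceptional sequence are linearly independent modulo the radical of $\chi$. So the next result applies to all numerically finite categories.

\begin{corollary}\label{corollary:Finite}
If the exceptional sequences in $\AA$ have bounded length, then $\AA$ is derived equivalent to $\md\Lambda$ for a hereditary artin algebra $\Lambda$, to a tube, or to $\coh\OO$ for a hereditary order $\OO$ on a regular projective curve over $k$.
\end{corollary}

\begin{proof}
In case (1), a proper inclusion between members of the union increases the rank of the Grothendieck group. This rank is the length of an exceptional sequence, so the union stabilizes. A tube with $n$ simple objects has an exceptional sequence of length $n-1$. So in cases (2) and (3), the chains in Proposition \ref{proposition:BigTube}(1) have bounded length, and the union stabilizes as well.
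\end{proof}

We end with the categories which have no exceptional objects. Over an algebraically closed field, these were determined in \cite{R3}.

\begin{corollary}
If $\AA$ has no exceptional objects, then $\AA$ is derived equivalent to a tube with one simple object, or to $\coh\OO$ for a maximal order $\OO$ on a regular projective curve over $k$.
\end{corollary}

\begin{proof}
Apply Corollary \ref{corollary:Finite}. The category $\md\Lambda$ has exceptional objects, and so does every tube with more than one simple object.
\end{proof}

\end{document}
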